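\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\As}{\operatorname{As}}
\newcommand{\AI}{\operatorname{AI}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\PP}{\mathcal{P}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
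\numberwithin{equation}{section}

\begin{document}

\title{Galois representations for unitary groups without discrete series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach $\ell$-adic Galois representations to the cohomological discrete automorphic representations of every unitary group over a totally real field. The quadratic extension defining the group may have any signature, so the group need not have discrete series and the extension need not be CM. We deduce this from a theorem on polarizable regular algebraic cusp forms on $\GL(n)$ over quadratic extensions of totally real and CM fields. The proof induces a twist of the form to a CM field, where it has irregular weight but is visible in coherent cohomology, and then splits the resulting Galois representation in half. As a further case, we treat all regular algebraic cusp forms on $\GL(2)$ over a quadratic extension of a totally real field.
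\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A conjecture of Clozel~\cite{Clo} predicts that a regular algebraic cuspidal representation of $\GL_n$ over a number field $K$ has an associated $n$-dimensional Galois representation. This is known when $K$ is totally real or CM~\cite{HLTT, Sch}. Other fields already arise for groups defined over totally real fields. For example, the special unitary group of the hermitian form $\langle 1, 1, -\sqrt 2\rangle$ for the extension $\Q(\sqrt[4]{2})/\Q(\sqrt 2)$ gives a cocompact lattice in $\SL_3(\R)$. The cohomology of its congruence subgroups should be governed by Galois representations of $\Q(\sqrt[4]{2})$, a field with both real and complex places.

In this paper, we construct such representations. The locally symmetric spaces involved are not hermitian. We get around this by transferring the Hecke eigenvalues to a representation of twice the rank, which does not contribute to singular cohomology but descends to the coherent cohomology of a unitary Shimura variety.

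We prove three results:
\begin{enumerate}
\item First, we attach Galois representations to polarizable cusp forms on $\GL_n$ over quadratic extensions of totally real and CM fields (Theorem~\ref{thm:A}).
\item Next, we treat all unitary groups over totally real fields (Theorem~\ref{thm:B}).
\item Finally, we treat $\GL_2$ over a quadratic extension of a totally real field, in every regular weight and with any central character (Theorem~\ref{thm:C}).
\end{enumerate}
The precise statements come first, and the method is described in Section~\ref{subsec:overview}.

\subsection{Polarizable representations}

Fix a prime $\ell$ and an isomorphism $\C \cong \Ql$, which we suppress from the notation. Galois representations are continuous and have coefficients in $\Ql$. Let $\Pi$ be an automorphic representation of $\GL_n(\A_K)$, and let $v \nmid \ell$ be a finite place where $\Pi$ is unramified. We say that a representation $\rho$ of $G_K$ \emph{matches} $\Pi$ at $v$ if $\rho$ is unramified at $v$ and the eigenvalues of a geometric Frobenius $\rho(\Frob_v)$ are the Satake parameters of $\Pi_v \otimes |\det|^{(1-n)/2}$.

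\begin{definition}\label{def:datum}
A \emph{quadratic datum} $(K, K_1, \sigma)$ consists of a totally real or CM field $K_1$, a quadratic extension $K/K_1$, and an automorphism $\sigma$ of $K$ with $\sigma^2 = 1$ which restricts to complex conjugation on $K_1$. A cuspidal representation $\Pi$ of $\GL_n(\A_K)$ is \emph{$\sigma$-polarizable} if
\[
\Pi^\sigma \cong \Pi^\vee \otimes (\mu \circ N_{K/K^\sigma})
\]
for some Hecke character $\mu$ of the fixed field $K^\sigma$.
\end{definition}

There are three kinds of quadratic data:
\begin{itemize}
\item $K_1$ is totally real and $\sigma$ generates $\Gal(K/K_1)$;
\item $K_1$ is CM and $K$ is its compositum with another quadratic extension $K^\sigma$ of its maximal totally real subfield;
\item $K_1$ is totally real and $\sigma = 1$.
\end{itemize}

\begin{thmx}\label{thm:A}
Let $(K, K_1, \sigma)$ be a quadratic datum and let $\Pi$ be a $\sigma$-polarizable regular algebraic cuspidal representation of $\GL_n(\A_K)$. There is a unique semisimple representation
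\[
\rho(\Pi) \colon G_K \to \GL_n(\Ql)
\]
with the following property. If $u \nmid \ell$ is a finite place of $K_1$ and $\Pi$ is unramified above $u$, then $\rho(\Pi)$ matches $\Pi$ at each place of $K$ above $u$.
\end{thmx}

There is no hypothesis on $\ell$, on the signature of $K$, or on the signs of $\mu$ at real places. The place $u$ may be inert or ramified in $K$.

\subsection{Special case: unitary groups}

By a unitary group for a quadratic extension we mean any inner form of the quasi-split one. Its standard base change map sends an unramified representation to an unramified representation of $\GL_N$. We say that an automorphic representation has \emph{cohomological weight} if its infinitesimal character is that of an irreducible algebraic representation.

\begin{thmx}[Theorem~\ref{thm:unitary}]\label{thm:B}
Let $F$ be totally real, let $K/F$ be any quadratic extension, and let $G$ be a unitary group in $N$ variables for $K/F$. Let $\pi$ be a discrete automorphic representation of $G(\A_F)$ of cohomological weight. Then there is a semisimple representation $G_K \to \GL_N(\Ql)$ which matches the base change of $\pi$ at all but finitely many places.
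\end{thmx}

If a real place $u$ of $F$ splits in $K$, then $G(F_u)$ is an inner form of $\GL_N(\R)$, and has no discrete series for $N \geq 3$. Taking exactly one split place, and $G$ compact at the other real places, produces arithmetic lattices in $\SL_N(\R)$. For these lattices $K$ is neither totally real nor CM unless $F = \Q$.

\subsection{Special case: $\GL_2$}

Every cuspidal representation of $\GL_2$ is $\sigma$-polarizable for $\sigma = 1$. In rank two the duality hypothesis therefore disappears.

\begin{thmx}[Theorem~\ref{thm:GL2}]\label{thm:C}
Let $K$ be a quadratic extension of a totally real field. Every regular algebraic cuspidal representation of $\GL_2(\A_K)$ is matched, at all but finitely many places, by an irreducible two-dimensional representation of $G_K$.
\end{thmx}

\begin{remark}
We use Mok's classification for quasi-split unitary groups~\cite{Mok15}, both directly and through~\cite{FP}. Theorem~\ref{thm:B} also uses Shin's weak transfer~\cite{Shin}. These works rest on the stabilization of the twisted trace formula, and hence assume the twisted weighted fundamental lemma. Our results inherit this dependence.
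\end{remark}

\begin{remark}
We prove nothing about the places above $\ell$, or the places where $\Pi$ is ramified. Torsion classes and non-polarizable representations are also outside the scope of the method.
\end{remark}

\subsection{Overview of the proofs}\label{subsec:overview}

Adjoining an imaginary quadratic field to $K$ gives a field $L$ which is quadratic over a CM field $E$. It carries an involution $\iota$ extending both $\sigma$ and the complex conjugation of $E$. The proof of Theorem~\ref{thm:A} has three ingredients.
\begin{enumerate}
\item The automorphic induction from $L$ to $E$ of a regular representation has each weight repeated at most twice. Such representations have Galois representations if they are conjugate self-dual, algebraic, and of the right sign~\cite{FP, GK, PS}.
\item In irregular weight, the sign cannot be read off from the weights. We show that a single twist of the base change $\Pi_L$ meets all three conditions (Propositions~\ref{prop:twist} and~\ref{prop:induction}). This is done over $L$, where the weight is still regular, using the real places of $L_0 = L^\iota$.
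\item The resulting $2n$-dimensional representation of $G_L$ mixes $\Pi_L$ with its conjugate over $E$. We separate the two by twisting with characters of prime order (Proposition~\ref{prop:split}).
\end{enumerate}
Varying the imaginary quadratic field, we then descend from $L$ to $K$.

For $K_1$ totally real, Table~\ref{table:places} shows where the real places in (2) come from. A field of mixed signature has places of both types, so $L_0$ has a real place in either case.

\begin{table}[h]
\begin{tabular}{c|c|c}
$\sigma$ & $L_0$ & real places of $L_0$ lie above \\ \hline
trivial & $K$ & real places of $K_1$ that split in $K$ \\
non-trivial & the third quadratic subextension & real places of $K_1$ that become complex in $K$
\end{tabular}
\medskip
\caption{The fixed field of $\iota$ in the biquadratic extension $L = KE$ of $K_1$.}
\label{table:places}
\end{table}

\subsection{Comparison with previous work}

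The idea of reaching a non-hermitian space through forms of low weight is due to Harris--Soudry--Taylor~\cite{HST} and Taylor~\cite{Tay}. They lifted Bianchi forms with Galois-invariant central character to $\operatorname{GSp}_4$, and used quadratic twists to isolate a two-dimensional representation. Berger--Harcos~\cite{BH} refined this argument and Mok~\cite{Mok14} extended it to CM fields. Our Proposition~\ref{prop:split} is a version of their twisting argument in arbitrary rank.

The closest earlier result is that of Boxer--Calegari--Gee--Pilloni~\cite[\S2.7]{BCGP}. They observed that the method works for $\GL_2$ over any quadratic extension of a totally real field. Their transfer again goes through $\operatorname{GSp}_4$, so it is confined to rank two and restricts the central character. In higher rank, Harris--Lan--Taylor--Thorne~\cite{HLTT} and Scholze~\cite{Sch} need no duality hypothesis, but their base field is totally real or CM.

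Several other devices below are borrowed. Twisting an essentially self-dual representation into a conjugate self-dual one is standard for CM extensions; see~\cite[\S4.3]{CHT}. Deducing the parity of a multiplier from descent to a classical group is the idea of Patrikis's sign theorem~\cite{Pat}. The patching argument goes back to Blasius--Ramakrishnan~\cite{BR}.

\section{Preliminaries: signs and irregular weights}

We identify Hecke characters of finite order with Galois characters, so that uniformizers correspond to geometric Frobenius elements. We write $\Pi \otimes \chi$ for $\Pi \otimes (\chi \circ \det)$. For $a \in \frac12 \Z$, the symbol $(z/\bar z)^a$ denotes the character $(z/|z|)^{2a}$ of $\C^\times$.

\subsection{Regular algebraic representations}

A cuspidal representation $\Pi$ of $\GL_n(\A_K)$ is \emph{regular algebraic} if, at each embedding $K \hookrightarrow \C$, its infinitesimal character consists of $n$ distinct elements of $\frac{n-1}{2} + \Z$. By Clozel's purity lemma~\cite[Lemme 4.9]{Clo}, there is then an integer $k$ such that $\Pi \otimes |\cdot|^{-k/2}$ is unitary and its parameter at each complex place has the form
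\begin{equation}\label{eqn:pure}
\bigoplus_{i=1}^n (z/\bar z)^{a_i}, \qquad a_i \in \tfrac{n-1-k}{2} + \Z \text{ distinct}.
\end{equation}
We call the $a_i$ the \emph{exponents}. The Hecke polynomials of $\Pi \otimes |\cdot|^{(1-n)/2}$ have coefficients in a single number field~\cite[Th\'eor\`eme 3.13]{Clo}.

\begin{theorem}[{\cite{HLTT, Sch, Var}}]\label{thm:HLTT}
Let $K$ be totally real or CM and let $\Pi$ be regular algebraic and cuspidal. There is a semisimple representation of $G_K$ which matches $\Pi$ at every place $v \nmid \ell$ where $\Pi$ is unramified.
\end{theorem}

\subsection{The sign of a conjugate self-dual representation}

Let $L/L_0$ be a quadratic extension of number fields, with involution $\iota$ and quadratic character $\eta$. The Asai representations $\As^\pm$ of $(\GL_n(\C) \times \GL_n(\C)) \rtimes \langle \iota \rangle$ act on $\C^n \otimes \C^n$, with $\iota(x \otimes y) = \pm\, y \otimes x$. Thus $\As^- = \As^+ \otimes \eta$, and
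\begin{equation}\label{eqn:Asai_twist}
L^S(s, \Pi \otimes \chi, \As^\pm) = L^S(s, \Pi, \As^\pm \otimes \chi|_{\A_{L_0}^\times}).
\end{equation}
Here and below, $S$ is a sufficiently large finite set of places.

\begin{theorem}[Shahidi, Mok]\label{thm:sign}
Let $\Pi$ be a unitary cuspidal representation of $\GL_n(\A_L)$.
\begin{enumerate}
\item The functions $L^S(s, \Pi, \As^\pm)$ are meromorphic and do not vanish at $s = 1$.
\item If $\Pi^\iota \cong \Pi^\vee$, then $L^S(s, \Pi, \As^b)$ has a pole at $s = 1$ for exactly one $b \in \{\pm 1\}$, called the \emph{sign} of $\Pi$.
\item In that case, at each place of $L$ fixed by $\iota$, the parameter of $\Pi$ is conjugate self-dual of parity $b$.
\end{enumerate}
\end{theorem}

Part (1) is~\cite[Theorem 5.1]{Sha}. Part (2) follows, since the product of the two functions is $L^S(s, \Pi \times \Pi^\iota)$, which has a simple pole. Part (3) is~\cite[Lemma 2.2.1, Theorems 2.4.10 and 2.5.4]{Mok15}. None of these requires $L$ to be CM.

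\begin{corollary}\label{cor:parity}
Suppose that $\Pi^\iota \cong \Pi^\vee$ has sign $b$. Suppose also that, at a complex place above a real place of $L_0$, its parameter is $\bigoplus_i (z/\bar z)^{a_i}$ with the $a_i$ distinct. Then $(-1)^{2a_i} = b$ for all $i$.
\end{corollary}

\begin{proof}
Each summand is its own conjugate dual and occurs once. The form of parity $b$ therefore restricts to a non-degenerate form on each summand. The parity of a conjugate self-dual character of $\C^\times$ is its value at $-1$.
\end{proof}

\subsection{Weakly regular representations}

The next theorem is the only input from coherent cohomology. It is the even rank case of~\cite[Theorem 9.10]{FP}, which builds on~\cite{GK, PS}. In the terminology used there, $\pi$ is algebraic, weakly regular and odd.

\begin{theorem}[Fakhruddin--Pilloni]\label{thm:FP}
Let $E$ be a CM field with complex conjugation $c$, and let $\pi$ be a unitary cuspidal representation of $\GL_{2n}(\A_E)$. Assume that:
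\begin{enumerate}
\item $\pi^c \cong \pi^\vee$, with sign $-1$;
\item each archimedean parameter of $\pi$ is $\bigoplus_i (z/\bar z)^{a_i}$, where $a_i \in \frac12 + \Z$ and no value occurs more than twice.
\end{enumerate}
Then there is a semisimple representation of $G_E$ which matches $\pi$ at every place not above $\ell$ where $\pi$ is unramified.
\end{theorem}

\subsection{Base change, induction and patching}

We use the following results of Arthur--Clozel~\cite[Ch.~3, Theorems 4.2, 5.1 and 6.2]{AC}. Let $L/E$ be any quadratic extension, with involution $\tau$.
\begin{itemize}
\item A cuspidal representation $\pi$ over $E$ has a base change $\pi_L$, compatible with local base change. It is cuspidal unless $\pi$ is isomorphic to its twist by the quadratic character of $L/E$.
\item A cuspidal representation $\Sigma$ of $\GL_n(\A_L)$ with $\Sigma^\tau \not\cong \Sigma$ has a cuspidal automorphic induction $\AI(\Sigma)$ on $\GL_{2n}(\A_E)$, whose base change is $\Sigma \boxplus \Sigma^\tau$.
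\end{itemize}
A character fixing $\pi$ under twisting is unramified wherever $\pi$ is. Hence $\pi_L$ is cuspidal if $L/E$ ramifies at a place where $\pi$ does not. In particular, it is cuspidal for all but finitely many $L$.

\begin{lemma}[{\cite[Lemma 1]{Sor}}]\label{lemma:patching}
Let $\mathcal I$ be a family of quadratic extensions of $K$ such that each finite place of $K$ splits in infinitely many members. Suppose given, for each $L \in \mathcal I$, a semisimple $n$-dimensional representation $\rho_L$ of $G_L$. Assume that the class of $\rho_L$ is $\Gal(L/K)$-invariant, and that $\rho_L \cong \rho_{L'}$ on $G_{LL'}$ for all $L, L' \in \mathcal I$. Then there is a semisimple representation of $G_K$ whose restriction to each $G_L$ is $\rho_L$.
\end{lemma}

\section{Transfer to a CM field}\label{sec:transfer}

In this section, $F$ is totally real and $L/F$ is biquadratic with group $\{1, \tau, \iota, \tau\iota\}$. We assume that
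\[
E = L^\tau \text{ is CM}, \qquad L_0 = L^\iota \text{ has a real place}.
\]
Then $L$ is totally complex, and $\iota$ restricts to complex conjugation on $E$. Let $\eta$ be the quadratic character of $L/L_0$. Signs of representations over $L$ are taken with respect to $L/L_0$.

For a cuspidal representation $\Pi$ over $L$, let $\PP(\Pi)$ be the set of finite places $w \nmid \ell$ of $L$ such that $w$ has four distinct conjugates over $F$ and $\Pi$ is unramified at $w$ and $\tau w$. This set contains almost all places of degree one over $\Q$, so it has density one.

\begin{definition}
A unitary cuspidal representation $\Sigma$ of $\GL_n(\A_L)$ is \emph{normalized} if:
\begin{enumerate}
\item $\Sigma^\iota \cong \Sigma^\vee$, with sign $-1$;
\item each archimedean parameter is $\bigoplus_i (z/\bar z)^{a_i}$ with distinct $a_i \in \frac12 + \Z$;
\item there is a finite place $w_0$ such that $\Sigma$ is ramified at $w_0$ and unramified at $\tau w_0$.
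\end{enumerate}
\end{definition}

By~\eqref{eqn:Asai_twist}, conditions (1) and (2) are preserved under twisting by a character of finite order which is trivial on $\A_{L_0}^\times$.

\subsection{The choice of twist}

\begin{proposition}\label{prop:twist}
Let $\Pi$ be a regular algebraic cuspidal representation of $\GL_n(\A_L)$ with $\Pi^\iota \cong \Pi^\vee \otimes (\mu \circ N_{L/L_0})$, and let $w \in \PP(\Pi)$. There is a Hecke character $\lambda$ of $L$, unramified at $w$ and $\tau w$, such that $\Pi \otimes \lambda$ is normalized.
\end{proposition}

\begin{proof}
\emph{Step 1: the exponents.} Extend the quadratic character of $E/F$ to a unitary Hecke character of $E$, and let $\alpha$ be its composite with $N_{L/E}$. Then $\alpha|_{\A_{L_0}^\times} = \eta$, so $\alpha \alpha^\iota = 1$. Each archimedean component of $\alpha$ is an odd power of $z/|z|$.

The exponents in~\eqref{eqn:pure} lie in the same class modulo $\Z$ at all places. We can therefore choose $e \in \{0,1\}$ so that all the exponents of
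\[
\Pi_0 = \Pi \otimes \alpha^e |\cdot|^{-k/2}
\]
lie in $\frac12 + \Z$. With $\mu_0 = \mu |\cdot|^{-k}$, we have
\begin{equation}\label{eqn:duality}
\Pi_0^\iota \cong \Pi_0^\vee \otimes (\mu_0 \circ N_{L/L_0}).
\end{equation}

\emph{Step 2: $\mu_0$ has finite order.} Let $\omega$ be the central character of $\Pi_0$. Then $\omega^2$ is unitary and algebraic. Taking central characters in~\eqref{eqn:duality} and restricting to $\A_{L_0}^\times$ gives
\[
\mu_0^{2n} = \omega^2|_{\A_{L_0}^\times}.
\]
An algebraic Hecke character of a field with a real place is a power of the norm times a character of finite order. As $\mu_0^{2n}$ is unitary, $\mu_0$ has finite order.

\emph{Step 3: the parity of $\mu_0$.} Extend $\mu_0^{-1}$ to a unitary Hecke character $\chi_0$ of $L$, not necessarily algebraic. By~\eqref{eqn:duality}, the representation $\Pi_0 \otimes \chi_0$ is conjugate self-dual. Replacing $(\mu_0, \chi_0)$ by $(\mu_0 \eta, \chi_0 \alpha)$ preserves~\eqref{eqn:duality} and, by~\eqref{eqn:Asai_twist}, changes the sign. We may thus assume that $\Pi_0 \otimes \chi_0$ has sign $-1$.

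Let $u$ be a real place of $L_0$. The component of $\chi_0$ above $u$ is trivial on $\R_{>0}$, so it equals $(z/|z|)^m$ for an integer $m$, and $\mu_{0,u}(-1) = (-1)^m$. The exponents of $\Pi_0 \otimes \chi_0$ above $u$ are distinct and lie in $\frac{1+m}{2} + \Z$. By Corollary~\ref{cor:parity}, $m$ is even. Hence $\mu_0$ is trivial at every real place. Having finite order, it is also trivial at every complex place.

\emph{Step 4: a twist of finite order.} By Step 3 and Lemma~\ref{lemma:extension}, the character $\mu_0^{-1}$ extends to a Hecke character $\chi$ of $L$ of finite order. The characters $\chi$ and $\chi_0$ agree on $\A_{L_0}^\times$, so $\Pi_0 \otimes \chi$ is conjugate self-dual of sign $-1$. It has the same archimedean parameters as $\Pi_0$. Thus $\Pi \otimes \lambda_0$ satisfies (1) and (2), where $\lambda_0 = \chi \alpha^e |\cdot|^{-k/2}$.

\emph{Step 5: ramification.} Choose $w_0 \in \PP(\Pi)$ not conjugate to $w$. By Theorem~\ref{thm:GW}, there is a Hecke character $\theta$ of finite order such that:
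\begin{itemize}
\item $\lambda_0 \theta$ is unramified at $w$, $\tau w$, $\tau w_0$, and ramified at $w_0$;
\item $\theta$ is trivial at the images of these four places under $\iota$.
\end{itemize}
The character $\theta/\theta^\iota$ is trivial on $\A_{L_0}^\times$. Hence $\lambda = \lambda_0 \theta/\theta^\iota$ has the required properties.
\end{proof}

\subsection{The induced representation}

Let $\Sigma$ be normalized. For $w \in \PP(\Sigma)$, write $A_w(\Sigma)$ for the multiset of Satake parameters of $\Sigma_w \otimes |\det|^{(1-2n)/2}$.

\begin{proposition}\label{prop:induction}
There is a semisimple representation $R(\Sigma) \colon G_L \to \GL_{2n}(\Ql)$ which is unramified at each $w \in \PP(\Sigma)$, with Frobenius eigenvalues
\[
A_w(\Sigma) \sqcup A_{\tau w}(\Sigma).
\]
\end{proposition}

\begin{proof}
We check that the induction $\pi = \AI(\Sigma)$ to $E$ satisfies the hypotheses of Theorem~\ref{thm:FP}. It is cuspidal, since condition (3) gives $\Sigma^\tau \not\cong \Sigma$. By strong multiplicity one,
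\[
\pi^c \cong \AI(\Sigma^\iota) \cong \pi^\vee.
\]
Each archimedean parameter of $\pi$ is the sum of two archimedean parameters of $\Sigma$. Its exponents therefore lie in $\frac12 + \Z$, and none occurs more than twice.

It remains to compute the sign. Let $V_g$, for $g \in \Gal(L/F)$, be copies of $\C^n$. The group $\GL_n(\C)^4 \rtimes \Gal(L/F)$ acts on $V = \bigoplus_g V_g$, with $\Gal(L/F)$ permuting the summands. The pullback to this group of the representation $\As^-$ for $E/F$ is
\[
(V_1 \oplus V_\tau) \wedge (V_\iota \oplus V_{\tau\iota}) \subseteq {\textstyle\bigwedge^2} V.
\]
This is the direct sum of the two subrepresentations
\[
(V_1 \wedge V_\iota) \oplus (V_\tau \wedge V_{\tau\iota}), \qquad (V_1 \wedge V_{\tau\iota}) \oplus (V_\tau \wedge V_\iota).
\]
The first is induced from $\As^-$ for $L/L_0$. The second is induced from $\As^-$ for $L/L_0'$, where $L_0' = L^{\tau\iota}$. Consequently,
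\begin{equation}\label{eqn:factorization}
L^S(s, \pi, \As^-_{E/F}) = L^S(s, \Sigma, \As^-_{L/L_0}) \cdot L^S(s, \Sigma, \As^-_{L/L_0'}).
\end{equation}
The first factor has a pole at $s = 1$, because $\Sigma$ has sign $-1$. The second does not vanish there, by Theorem~\ref{thm:sign}(1). Hence $\pi$ has sign $-1$.

Let $R(\Sigma)$ be the restriction to $G_L$ of the representation given by Theorem~\ref{thm:FP}. If $w \in \PP(\Sigma)$, the place of $E$ below $w$ splits in $L$, and the component of $\pi$ there is $\Sigma_w \boxplus \Sigma_{\tau w}$. This gives the stated eigenvalues.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}}

\subsection{Separating the two conjugates}

We keep the notation of Section~\ref{sec:transfer}.

\begin{proposition}\label{prop:split}
Let $\Sigma$ be normalized. There is a semisimple representation $\rho \colon G_L \to \GL_n(\Ql)$ which is unramified at each $w \in \PP(\Sigma)$, with Frobenius eigenvalues $A_w(\Sigma)$.
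\end{proposition}

\begin{proof}
Write $G = G_L$, $R = R(\Sigma)$, $N = \ker R$, $\PP = \PP(\Sigma)$ and $A_w = A_w(\Sigma)$. Fix an odd prime $q > n$. Let $T_0$ consist of the places above $\ell$ and the conjugates of the places where $\Sigma$ ramifies. Call a Hecke character $\psi$ of $L$ a \emph{test character} if:
\begin{itemize}
\item $\psi^q = 1$, $\psi$ is trivial on $\A_{L_0}^\times$, and $\psi$ is unramified on $T_0$;
\item there is a place $x \in \PP$ at which $\psi$ is ramified and $\psi^\tau$ is not.
\end{itemize}
Test characters exist by Lemma~\ref{lemma:test}. Fix one, and put $H = \ker \psi \cap \ker \psi^\tau$.

The twist $\Sigma \otimes \psi$ is again normalized. Let $R' = R(\Sigma \otimes \psi)$. If $w \in \PP$ and $\psi$, $\psi^\tau$ are unramified at $w$, then $R'(\Frob_w)$ has eigenvalues
\begin{equation}\label{eqn:twisted}
\psi(\Frob_w) A_w \ \sqcup \ \psi^\tau(\Frob_w) A_{\tau w}.
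\end{equation}

\emph{Step 1: decomposing $R'$.} By~\eqref{eqn:twisted} and Chebotarev's theorem, $R$ and $R'$ have the same trace on $H$. Their restrictions to $H$ are semisimple, so $R'|_H \cong R|_H$. In particular, $R'$ is trivial on $N \cap H$.

The inertia groups at $x$ and $\tau x$ lie in $N$, and their images under $(\psi, \psi^\tau)$ generate $\mu_q \times \mu_q$. Hence $G = NH$. Since $N$ and $H$ are normal,
\[
G/(N \cap H) \cong G/N \times G/H, \qquad G/H \cong \mu_q \times \mu_q.
\]
We can therefore write
\[
R' \cong \bigoplus_{\xi} R_\xi \otimes \xi,
\]
where $\xi$ runs over the characters of $G/H$ and each $R_\xi$ is a representation of $G/N$. Restricting to $H$, which surjects onto $G/N$, shows that $\bigoplus_\xi R_\xi \cong R$.

\emph{Step 2: the characters that occur.} Let $g \in N$. By Chebotarev's theorem, $g$ is a limit of elements $\Frob_w \in gH$ to which~\eqref{eqn:twisted} applies. The characteristic polynomials of $R(\Frob_w)$ tend to $(X-1)^{2n}$, so all the elements of $A_w$ and $A_{\tau w}$ tend to $1$. Passing to the limit in~\eqref{eqn:twisted} gives
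\[
\sum_\xi (\dim R_\xi)\, \xi(g) = \tr R'(g) = n \psi(g) + n \psi^\tau(g).
\]
As $N$ surjects onto $G/H$, only $\psi$ and $\psi^\tau$ occur, and
\begin{equation}\label{eqn:halves}
R \cong R_\psi \oplus R_{\psi^\tau}, \qquad R' \cong (R_\psi \otimes \psi) \oplus (R_{\psi^\tau} \otimes \psi^\tau),
\end{equation}
with both summands of dimension $n$. Put $\rho_\psi = R_\psi$. It is unramified on $\PP$, being a summand of $R$.

\emph{Step 3: Frobenius eigenvalues.} Let $w$ be as in~\eqref{eqn:twisted}. Put $\zeta = \psi(\Frob_w)$ and $\zeta' = \psi^\tau(\Frob_w)$, and suppose that $\zeta \neq \zeta'$. For $1 \leq m \leq n$, set
\[
y_m = \tr R_\psi(\Frob_w^m) - \sum_{a \in A_w} a^m, \qquad y_m' = \tr R_{\psi^\tau}(\Frob_w^m) - \sum_{a \in A_{\tau w}} a^m.
\]
The two isomorphisms in~\eqref{eqn:halves} give
\[
y_m + y_m' = 0, \qquad \zeta^m y_m + \zeta'^m y_m' = 0.
\]
Since $\zeta/\zeta'$ has order $q > n$, it follows that $y_m = 0$. By Newton's identities, the eigenvalues of $\rho_\psi(\Frob_w)$ are $A_w$.

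\emph{Step 4: the remaining places.} Let $w \in \PP$ be arbitrary. Apply Lemma~\ref{lemma:test} with a set $T$ containing $T_0$, $w$, and the places where $\psi$ ramifies. We obtain a test character $\varphi$, with distinguished place $x' \notin T$, such that $\varphi(\Frob_w) \neq \varphi^\tau(\Frob_w)$. Consider the open and closed set
\[
U = \{ g \in G \mid \psi(g) \neq \psi^\tau(g) \text{ and } \varphi(g) \neq \varphi^\tau(g) \}.
\]
By Step 3 and Chebotarev's theorem, $\rho_\psi$ and $\rho_\varphi$ have the same trace on $U$.

We claim that $UN = G$. Given $g \in G$, multiply it by an element of the inertia group at $x$ to arrange the first inequality. Then multiply by an element of the inertia group at $x'$ to arrange the second. This leaves $\psi(g)$ and $\psi^\tau(g)$ unchanged. Both inertia groups lie in $N$, which proves the claim.

Since $\rho_\psi$ and $\rho_\varphi$ factor through $G/N$, they have the same trace on $G$, and so are isomorphic. By Step 3 for $\varphi$, the eigenvalues of $\rho_\psi(\Frob_w)$ are $A_w$. We take $\rho = \rho_\psi$.
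\end{proof}

\begin{corollary}\label{cor:L}
Let $\Pi$ be as in Proposition~\ref{prop:twist}. There is a semisimple representation of $G_L$ which matches $\Pi$ at every place in $\PP(\Pi)$.
\end{corollary}

\begin{proof}
Fix $w \in \PP(\Pi)$, and let $\Sigma = \Pi \otimes \lambda$ be as in Proposition~\ref{prop:twist}. With $\beta = \lambda |\cdot|^{-n/2}$, we have
\[
\Sigma \otimes |\cdot|^{(1-2n)/2} = (\Pi \otimes |\cdot|^{(1-n)/2}) \otimes \beta.
\]
The archimedean parameters of the left side and of $\Pi \otimes |\cdot|^{(1-n)/2}$ are sums of characters $z^a \bar z^b$ with $a, b \in \Z$. Hence $\beta$ is algebraic. Let $\beta_\ell$ be the associated Galois character.

If $\rho$ is given by Proposition~\ref{prop:split}, then $\rho \otimes \beta_\ell^{-1}$ matches $\Pi$ at $w$ and at almost all other places of $\PP(\Pi)$. By Chebotarev's theorem, its isomorphism class does not depend on $w$.
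\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Uniqueness follows from Chebotarev's theorem. By Theorem~\ref{thm:HLTT}, we may assume that $K$ is neither totally real nor CM.

\emph{Step 1: auxiliary fields.} Let $M$ be an imaginary quadratic field such that $L = K \otimes_\Q M$ is a field and $\Pi_L$ is cuspidal. This excludes finitely many $M$. Put
\[
E = K_1 \otimes_\Q M, \qquad \iota = \sigma \otimes c, \qquad F = E^\iota, \qquad L_0 = L^\iota,
\]
where $c$ is the complex conjugation of $M$. Then $E$ is CM and $\iota$ restricts to its complex conjugation. The field $L = L_0 E$ is biquadratic over the totally real field $F$.

If $L_0$ had no real place, it would be CM. Then $L$ would be CM, and its subfield $K$ would be totally real or CM. So $L_0$ has a real place, and we are in the setting of Section~\ref{sec:transfer}. Since $K^\sigma \subseteq L_0$, we have
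\[
\Pi_L^\iota \cong (\Pi^\sigma)_L \cong \Pi_L^\vee \otimes (\mu \circ N_{L_0/K^\sigma} \circ N_{L/L_0}).
\]
Corollary~\ref{cor:L} gives a representation $\rho_L$ matching $\Pi_L$ on $\PP(\Pi_L)$.

\emph{Step 2: descent to $K$.} Each finite place of $K$ splits in infinitely many of the fields $L$. The other hypotheses of Lemma~\ref{lemma:patching} hold by Chebotarev's theorem, because all the $\Pi_L$ are base changes of $\Pi$. We obtain a semisimple representation $\rho(\Pi)$ of $G_K$ which restricts to every $\rho_L$.

Let $p \neq \ell$ be a prime above which $K$ and $\Pi$ are unramified, and let $v \mid p$ have degree one. Choose $M$ in which $p$ splits. The places of $L$ above $v$ then have completion $\Q_p$, so they lie in $\PP(\Pi_L)$. Hence $\rho(\Pi)$ matches $\Pi$ at $v$.

\emph{Step 3: the other places.} Let $v$ be any place of $K$ allowed in the statement, and let $p$ be its residue characteristic. Put $F_1 = K_1^\sigma$, and let $u_0$ be the place of $F_1$ below $v$. The extension $K/F_1$ is quadratic or biquadratic. Hence
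\[
K_v = F_{1,u_0}(\sqrt{a_1}, \dots, \sqrt{a_r})
\]
for some $r \leq 2$ and $a_i \in F_{1,u_0}^\times$.

Choose distinct odd places $u_1, \dots, u_r \neq u_0$ of $F_1$ above which $K$ and $\Pi$ are unramified. By weak approximation, there are totally positive elements $b_i \in F_1$ such that $b_i/a_i$ is a square at $u_0$, $b_i$ is a uniformizer at $u_i$, and $b_i$ is a unit at $u_j$ for $j \notin \{0, i\}$. Put
\[
F' = F_1(\sqrt{b_1}, \dots, \sqrt{b_r}), \qquad K' = K \otimes_{F_1} F'.
\]
Adjoining $\sqrt{b_i}$ introduces ramification above $u_i$, where the previous field and the previous base change of $\Pi$ are unramified. It follows that $K'$ is a field and $\Pi_{K'}$ is cuspidal. Moreover, $(K', K_1F', \sigma \otimes 1)$ is a quadratic datum for which $\Pi_{K'}$ is polarizable.

Apply Step 1 to this datum, with $p$ split in $M$. We obtain fields $L \supseteq F \supseteq F'$ and a representation $\rho_L$. By Step 2 and Chebotarev's theorem,
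\[
\rho_L \cong \rho(\Pi)|_{G_L}.
\]
Let $w$ be a place of $L$ above $v$. By construction, the completions of $L$ and of $F'$ at $w$ both equal $K_v$. So $w$ has four distinct conjugates over $F$. The places $w$ and $\tau w$ lie above the same place of $K_1$, so $\Pi_L$ is unramified at both. Hence $w \in \PP(\Pi_L)$, and $\rho_L$ matches $\Pi_L$ at $w$. Since $L_w = K_v$, this says that $\rho(\Pi)$ matches $\Pi$ at $v$.
\end{proof}

\section{Unitary groups}

We recall the transfer that we need. For a unitary cuspidal representation $\Pi$ and $m \geq 1$, write
\[
\Pi[m] = \boxplus_{j=0}^{m-1}\ \Pi \otimes |\cdot|^{(m-1)/2 - j}.
\]

\begin{theorem}[{Shin~\cite{Shin}; Mok~\cite{Mok15} in the quasi-split case}]\label{thm:Shin}
Let $G$ be a unitary group in $N$ variables for a quadratic extension $K/K^\sigma$ of number fields, and let $\pi$ be a discrete automorphic representation of $G$. There are unitary cuspidal representations $\Pi_i$ of $\GL_{n_i}(\A_K)$ and integers $m_i \geq 1$ such that
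\[
\Pi = \Pi_1[m_1] \boxplus \dots \boxplus \Pi_t[m_t]
\]
is a representation of $\GL_N(\A_K)$ with $\Pi^\sigma \cong \Pi^\vee$. Its infinitesimal character and almost all its Satake parameters are the base changes of those of $\pi$.
\end{theorem}

The following contains Theorem~\ref{thm:B}. When $K_1$ is CM, it also covers some unitary groups over fields with complex places.

\begin{theorem}\label{thm:unitary}
Let $(K, K_1, \sigma)$ be a quadratic datum with $\sigma \neq 1$, and let $G$ be a unitary group in $N$ variables for $K/K^\sigma$. Let $\pi$ be a discrete automorphic representation of $G$ of cohomological weight. Then there is a semisimple $N$-dimensional representation of $G_K$ which matches the base change of $\pi$ at all but finitely many places.
\end{theorem}

\begin{proof}
Let $\Pi$ be as in Theorem~\ref{thm:Shin}. At each embedding of $K$, its infinitesimal character consists of $N$ distinct elements of $\frac{N-1}{2} + \Z$. That of $\Pi_i$ therefore consists of distinct elements of $\frac{N - m_i}{2} + \Z$. Hence the cuspidal representations
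\[
\Pi_{i,j} = \Pi_i \otimes |\cdot|^{(n_i + m_i - N - 1)/2 - j}, \qquad 0 \leq j < m_i,
\]
are regular algebraic. We claim that each $\Pi_{i,j}$ is matched almost everywhere by a Galois representation $\rho(\Pi_{i,j})$. If $K$ is totally real or CM, this is Theorem~\ref{thm:HLTT}.

Otherwise, some real place of $K^\sigma$ lies below a complex place $v$ of $K$. Indeed, this is clear when $K^\sigma = K_1$ is totally real. When $K_1$ is CM, the field $K$ is totally complex, and $K^\sigma$ has a real place because $K = K^\sigma K_1$ is not CM.

By~\eqref{eqn:pure}, the parameter of $\Pi_i$ at $v$ is a sum of characters $(z/\bar z)^a$. So $\Pi_i$ and $(\Pi_i^\sigma)^\vee$ have the same component at $v$. Since $\Pi^\sigma \cong \Pi^\vee$, the representation $(\Pi_i^\sigma)^\vee[m_i]$ is one of the summands of $\Pi$. If it were different from $\Pi_i[m_i]$, the infinitesimal character of $\Pi$ at $v$ would have a repeated entry. Thus $\Pi_i^\sigma \cong \Pi_i^\vee$. Each $\Pi_{i,j}$ is then $\sigma$-polarizable, with $\mu$ a power of the norm, and Theorem~\ref{thm:A} proves the claim.

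Finally,
\[
\Pi_{i,j} \otimes |\cdot|^{(1-n_i)/2} = \Pi_i \otimes |\cdot|^{(m_i-1)/2 - j} \otimes |\cdot|^{(1-N)/2}.
\]
So $\bigoplus_{i,j} \rho(\Pi_{i,j})$ matches $\Pi$ at almost all places.
\end{proof}

\section{Cusp forms on $\GL_2$}

\begin{theorem}\label{thm:GL2}
Let $K$ be a quadratic extension of a totally real field $F$, and let $\Pi$ be a regular algebraic cuspidal representation of $\GL_2(\A_K)$. There is an irreducible representation $\rho(\Pi) \colon G_K \to \GL_2(\Ql)$ which matches $\Pi$ above every finite place $u \nmid \ell$ of $F$ over which $\Pi$ is unramified.
\end{theorem}

\begin{proof}
If $\omega$ is the central character of $\Pi$, then $\Pi \cong \Pi^\vee \otimes \omega$. Theorem~\ref{thm:A} for the datum $(K, F, 1)$ gives a semisimple $\rho(\Pi)$ with the required matching.

Irreducibility follows by a standard argument. Suppose that $\rho(\Pi)$ is a sum of two characters. Almost all its Frobenius polynomials have coefficients in a fixed number field. A semisimple abelian $\ell$-adic representation with this property is locally algebraic, by the theorem of Waldschmidt and Henniart~\cite{Hen}. The two characters therefore come from algebraic Hecke characters $\lambda_1$ and $\lambda_2$. Then $\Pi \otimes |\cdot|^{-1/2}$ agrees with $\lambda_1 \boxplus \lambda_2$ at almost all places. Since $\Pi$ is cuspidal, this contradicts strong multiplicity one for isobaric representations~\cite{JS}.
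\end{proof}

\appendix

\section{Hecke characters}

We collect the existence statements used above.

\subsection{Prescribed local components}

\begin{theorem}[{Grunwald--Wang~\cite[Ch.~X, Theorem 5]{AT}}]\label{thm:GW}
Given characters of finite order of $L_w^\times$ at finitely many places $w$ of a number field $L$, there is a Hecke character of finite order with these local components. If the given characters are killed by an odd prime $q$, the Hecke character can be chosen to be killed by $q$.
\end{theorem}

\begin{lemma}\label{lemma:test}
Let $L/F$ be as in Section~\ref{sec:transfer} and let $q$ be an odd prime. Let $T$ be a finite $\Gal(L/F)$-stable set of finite places of $L$, and let $w \in T$ have four distinct conjugates. There are a Hecke character $\psi$ and a place $x \notin T$ with four distinct conjugates such that:
\begin{enumerate}
\item $\psi^q = 1$, $\psi$ is trivial on $\A_{L_0}^\times$, and $\psi$ is unramified on $T$;
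\item $\psi$ is ramified at $x$ and $\psi^\tau$ is not;
\item $\psi(\Frob_w) \neq \psi^\tau(\Frob_w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $x \notin T$ above a prime which splits completely in $L(\mu_q)$. Then $L_x^\times$ has a ramified character of order $q$. By Theorem~\ref{thm:GW}, there is a Hecke character $\theta$ with $\theta^q = 1$ which is:
\begin{itemize}
\item ramified at $x$, and trivial at the other three conjugates of $x$;
\item unramified and non-trivial at $w$, and trivial at the other places of $T$.
\end{itemize}
Take $\psi = \theta/\theta^\iota$. It agrees with $\theta$ at $x$ and $w$, and it is trivial at $\tau x$ and $\tau w$.
\end{proof}

\subsection{Extending characters of finite order}

When $L/L_0$ is a CM extension, the units of relative norm one form a finite group. In our setting this group can be infinite, and we control it with Chevalley's theorem~\cite[Th\'eor\`eme 1]{Che}: a subgroup of finite index in a finitely generated subgroup $\mathcal E \subseteq L^\times$ contains a congruence subgroup of $\mathcal E$.

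\begin{lemma}\label{lemma:extension}
Let $L/L_0$ be a quadratic extension of number fields, with involution $\iota$. Let $\nu$ be a Hecke character of $L_0$ of finite order which is trivial at all archimedean places. Then $\nu$ is the restriction of a Hecke character of $L$ of finite order.
\end{lemma}

\begin{proof}
For an integer $m \geq 1$, let $U(m) \subseteq \A_L^\times$ be the group of ideles whose finite part is a unit congruent to $1$ modulo $m$. It is stable under $\iota$. Choose $m$ so that $\nu$ is trivial on $U(m) \cap \A_{L_0}^\times$.

Let $\mathcal E$ be the group of units $\epsilon \in \mathcal O_L^\times$ with $\epsilon \epsilon^\iota = 1$, and put $\mathcal E_m = \mathcal E \cap U(m)$. The squares of elements of $\mathcal E_m$ form a subgroup of finite index in $\mathcal E$. By Chevalley's theorem, this subgroup contains $\mathcal E_{m'}$ for some multiple $m'$ of $m$.

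We claim that $\nu$ is trivial on $\A_{L_0}^\times \cap L^\times U(m')$. Let $a = xu$ lie in this intersection, with $x \in L^\times$ and $u \in U(m')$. Since $a = a^\iota$, we have
\[
x/x^\iota = u^\iota/u \in \mathcal E_{m'}.
\]
So $x/x^\iota = \epsilon^2 = \epsilon/\epsilon^\iota$ for some $\epsilon \in \mathcal E_m$. The element $x_0 = x/\epsilon$ therefore lies in $L_0^\times$, and
\[
a/x_0 = \epsilon u \in U(m) \cap \A_{L_0}^\times.
\]
Hence $\nu(a) = 1$, as claimed.

Thus $\nu$ factors through the image of $\A_{L_0}^\times$ in the finite abelian group $\A_L^\times / L^\times U(m')$, and it extends to that group.
\end{proof}

\begin{thebibliography}{BCGP21}

\bibitem[AC89]{AC} J.~Arthur and L.~Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud. 120, Princeton Univ. Press, 1989.

\bibitem[AT68]{AT} E.~Artin and J.~Tate, \emph{Class field theory}, Benjamin, 1968.

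\bibitem[BH07]{BH} T.~Berger and G.~Harcos, \emph{$\ell$-adic representations associated to modular forms over imaginary quadratic fields}, Int. Math. Res. Not. (2007), no.~23.

\bibitem[BR89]{BR} D.~Blasius and D.~Ramakrishnan, \emph{Maass forms and Galois representations}, in Galois groups over $\Q$, MSRI Publ. 16, Springer, 1989, 33--77.

\bibitem[BCGP21]{BCGP} G.~Boxer, F.~Calegari, T.~Gee, and V.~Pilloni, \emph{Abelian surfaces over totally real fields are potentially modular}, Publ. Math. IH\'ES \textbf{134} (2021), 153--501.

\bibitem[Che51]{Che} C.~Chevalley, \emph{Deux th\'eor\`emes d'arithm\'etique}, J. Math. Soc. Japan \textbf{3} (1951), 36--44.

\bibitem[Clo90]{Clo} L.~Clozel, \emph{Motifs et formes automorphes: applications du principe de fonctorialit\'e}, in Automorphic forms, Shimura varieties, and $L$-functions, Vol.~I, Academic Press, 1990, 77--159.

\bibitem[CHT08]{CHT} L.~Clozel, M.~Harris, and R.~Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES \textbf{108} (2008), 1--181.

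\bibitem[FP23]{FP} N.~Fakhruddin and V.~Pilloni, \emph{Hecke operators and the coherent cohomology of Shimura varieties}, J. Inst. Math. Jussieu \textbf{22} (2023), 1--69.

\bibitem[GK19]{GK} W.~Goldring and J.-S.~Koskivirta, \emph{Strata Hasse invariants, Hecke algebras and Galois representations}, Invent. Math. \textbf{217} (2019), 887--984.

\bibitem[HLTT16]{HLTT} M.~Harris, K.-W.~Lan, R.~Taylor, and J.~Thorne, \emph{On the rigid cohomology of certain Shimura varieties}, Res. Math. Sci. \textbf{3} (2016), Paper No.~37.

\bibitem[HST93]{HST} M.~Harris, D.~Soudry, and R.~Taylor, \emph{$l$-adic representations associated to modular forms over imaginary quadratic fields. I}, Invent. Math. \textbf{112} (1993), 377--411.

\bibitem[Hen82]{Hen} G.~Henniart, \emph{Repr\'esentations $l$-adiques ab\'eliennes}, in S\'eminaire de th\'eorie des nombres, Paris 1980--81, Progr. Math. 22, Birkh\"auser, 1982, 107--126.

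\bibitem[JS81]{JS} H.~Jacquet and J.~Shalika, \emph{On Euler products and the classification of automorphic forms. II}, Amer. J. Math. \textbf{103} (1981), 777--815.

\bibitem[Mok14]{Mok14} C.~P.~Mok, \emph{Galois representations attached to automorphic forms on $\GL_2$ over CM fields}, Compos. Math. \textbf{150} (2014), 523--567.

\bibitem[Mok15]{Mok15} C.~P.~Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. \textbf{235} (2015), no.~1108.

\bibitem[Pat15]{Pat} S.~Patrikis, \emph{On the sign of regular algebraic polarizable automorphic representations}, Math. Ann. \textbf{362} (2015), 147--171.

\bibitem[PS16]{PS} V.~Pilloni and B.~Stroh, \emph{Cohomologie coh\'erente et repr\'esentations galoisiennes}, Ann. Math. Qu\'e. \textbf{40} (2016), 167--202.

\bibitem[Sch15]{Sch} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. \textbf{182} (2015), 945--1066.

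\bibitem[Sha81]{Sha} F.~Shahidi, \emph{On certain $L$-functions}, Amer. J. Math. \textbf{103} (1981), 297--355.

\bibitem[Shi24]{Shin} S.~W.~Shin, \emph{Weak transfer from classical groups to general linear groups}, Essent. Number Theory \textbf{3} (2024), 19--62.

\bibitem[Sor20]{Sor} C.~Sorensen, \emph{A patching lemma}, in Shimura varieties, London Math. Soc. Lecture Note Ser. 457, Cambridge Univ. Press, 2020, 297--305.

\bibitem[Tay94]{Tay} R.~Taylor, \emph{$l$-adic representations associated to modular forms over imaginary quadratic fields. II}, Invent. Math. \textbf{116} (1994), 619--643.

\bibitem[Var24]{Var} I.~Varma, \emph{Local-global compatibility for regular algebraic cuspidal automorphic representations when $\ell \neq p$}, Forum Math. Sigma \textbf{12} (2024), e21.

\end{thebibliography}

\end{document}
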